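\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\oB}{\overline B}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\id}{id}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{example}{Example}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}
\newtheorem*{convention}{Convention}

\begin{document}

\title{Fulton--MacPherson compactifications characterize smooth manifolds}
\author{Claude}
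\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a converse to the construction of compactified configuration spaces. Suppose that the spaces of two, three and four distinct points in a compact connected metrizable space $X$ can be given boundaries over which the projection maps extend and the Fadell--Neuwirth theorem continues to hold. We show that $X$ is then a manifold, and that these purely topological data determine a smooth structure on it up to isotopy. For the usual compactifications of a smooth manifold we recover the given smooth structure. There is no restriction on dimension, so in particular a closed topological four-manifold has such compactifications if and only if it is smoothable. We identify the boundary strata as configuration spaces of nilpotent Lie groups modulo translations and dilations. These groups need not be abelian, and the spaces for which they can be taken to be Heisenberg groups are exactly the closed contact manifolds.
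\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The configuration spaces of a manifold depend only on its topology, but their Fulton--MacPherson compactifications are built using derivatives. Since these compactifications give invariants which separate smooth from topological phenomena, one would like to know how much of a smooth structure they require and how much of it they retain. We show that they require and retain all of it. We first make this precise, and then discuss earlier work.

\subsection{Basic definitions and the main theorem}

Throughout, $X$ is a compact connected metrizable space with more than one point, and $C_n(X)\subset X^n$ is the space of $n$-tuples of distinct points.

For a closed smooth manifold $M$, let $C_n[M]$ be the Fulton--MacPherson compactification of $C_n(M)$. Following Sinha \cite[\S3.3]{Sinha}, let $C_n\{M\}\subseteq C_n[M]$ be the union of $C_n(M)$ and the open face on which all $n$ points collide at comparable rates. Thus $C_2\{M\}=C_2[M]$ is the spherical blow-up of the diagonal. We single out four topological properties of these spaces.

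\begin{definition}
A map $E\to P$, with fibers $E_u$, is a \emph{submersion} if for each $v\in E_u$ there are open neighborhoods $U$ of $u$ in $P$ and $W$ of $v$ in $E_u$, and an open embedding $U\times W\to E$ over $U$ which is the inclusion on $u\times W$. We call this embedding a \emph{product chart}. Fiber bundles are submersions.
\end{definition}

\begin{definition}\label{D:FM}
A \emph{Fulton--MacPherson structure} on $X$ consists of locally compact separable metrizable spaces $C_n\{X\}$, for $n=2,3,4$, which contain $C_n(X)$ as a dense open subspace and satisfy the following. We write $\partial C_n\{X\}$ for the complement of $C_n(X)$ and set $C_1\{X\}=X$.
\begin{enumerate}
\item[(F1)] For $1\le m\le n\le4$, each map $C_n(X)\to C_m(X)$ which forgets and permutes points extends continuously to $C_n\{X\}\to C_m\{X\}$. If $m\ge2$, the extension sends boundary to boundary.
\item[(F2)] The first projection $(C_2\{X\},\partial C_2\{X\})\to X$ is a fiber bundle of pairs. Its fiber $(F,S)$ is compact, and $S$ has an open collar $S\times[0,1)$ in $F$.
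\item[(F3)] The projection $C_3\{X\}\to C_2\{X\}$ to the first two points is a surjective submersion.
\item[(F4)] The projections to the points $1,2,3$ and $1,2,4$ define a homeomorphism from $C_4\{X\}$ onto the complement of the diagonal in $C_3\{X\}\times_{C_2\{X\}}C_3\{X\}$.
\end{enumerate}
An \emph{isomorphism} of such structures is a homeomorphism $X\to X'$ whose powers extend to homeomorphisms $C_n\{X\}\to C_n\{X'\}$.
\end{definition}

Fadell and Neuwirth \cite{FN} showed that the projections between configuration spaces of a manifold are bundles whose fibers are again configuration spaces. The axioms ask that the first cases of this theorem hold up to the boundary. They involve no derivatives, distances, group laws or local models, and they say nothing about the other faces of a full compactification.

Two smooth structures on $X$ are \emph{isotopic} if some diffeomorphism between them is isotopic to the identity through homeomorphisms.

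\begin{theorem}\label{T:main}
\begin{enumerate}
\item If $X$ has a Fulton--MacPherson structure, then $X$ is a closed manifold, and the structure determines an isotopy class of smooth structures on $X$. This class is preserved by isomorphisms.
\item For a closed connected smooth manifold $M$ of positive dimension, the spaces $C_n\{M\}$ form a Fulton--MacPherson structure, and the class which it determines is that of $M$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{C:main}
The space $X$ has a Fulton--MacPherson structure if and only if it is homeomorphic to a closed smooth manifold.
\end{corollary}

Thus there is no such structure on Kervaire's PL manifold of dimension ten \cite{Kervaire}. Nor is there one on Freedman's four-manifold with intersection form $E_8\oplus E_8$ \cite{Freedman, Donaldson}, although its Kirby--Siebenmann invariant vanishes. The theorem also shows that the topology of the spaces $C_n\{M\}$, together with their projections, distinguishes any two closed manifolds which are not diffeomorphic.

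\subsection{Review of previous work}

The compactifications were defined for varieties by Fulton and MacPherson \cite{FM}, whose term ``screen'' we borrow, and for manifolds by Axelrod and Singer \cite{AS}. Sinha \cite{Sinha} gave them global coordinates, identified their strata with configurations in the tangent bundle, and constructed their projection maps.

Kupers \cite{Kupers} asked whether the construction extends to topological manifolds. He showed that it cannot extend naturally, since in dimensions two and higher the action of diffeomorphisms on $C_2[M]$ does not extend to homeomorphisms. That argument does not address whether a given nonsmoothable manifold has compactifications at all, and he left the PL case open. Corollary~\ref{C:main} settles both questions for compactifications satisfying (F1)--(F4), with no hypothesis of naturality.

Watanabe \cite{Watanabe} used Kontsevich's configuration space classes to distinguish smooth bundles of four-manifolds which are topologically trivial. Chen \cite{Chen} proved that these classes are determined by a framing and the topology of the compactified two-point bundle, and proposed that the topology of real blow-ups could distinguish smooth structures. Homotopy-theoretic data are known to retain less. Lin and Xie \cite{LX} showed that the classes depend only on a vector bundle structure on the tangent microbundle. Knudsen and Kupers \cite{KK} showed that embedding calculus does not distinguish homeomorphic closed simply connected smooth four-manifolds.

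Our methods come from other subjects. Gluck \cite{Gluck} characterized $C^1$ submanifolds of Euclidean space by limits of secants, which relies on the ambient linear structure. Nilpotent groups are known to arise from contracting automorphisms \cite{Siebert}, and as tangent cones of metric spaces with given dilations \cite{Buliga} or with unique tangents \cite{LeDonne}. Here neither distances nor dilations are given, and both the translations and the dilations come from the collar in (F2). The gluing of charts in Section~\ref{S:smooth} follows the pattern of Cheeger's finiteness theorem \cite{Cheeger} and of the Reifenberg theorem of Cheeger and Colding \cite[Appendix~1]{CC}. Our contact examples are a form of the Heisenberg tangent groupoid \cite{Ponge}.

The results of this paper are the following.
\begin{itemize}
\item The boundary strata of any Fulton--MacPherson structure consist of configurations in nilpotent Lie groups, up to translation and dilation (Theorem~\ref{T:strata}). This is a converse to Sinha's description of the strata.
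\item The Lie algebras of these groups form a vector bundle (Proposition~\ref{P:bundle}).
\item The structure determines a smooth structure, in every dimension (Theorem~\ref{T:main}). We construct an atlas directly, since smoothing theory fails for closed four-manifolds.
\item Closed contact manifolds are characterized by the existence of a structure whose groups are Heisenberg groups (Theorem~\ref{T:contact}).
\end{itemize}

\subsection{A comment on notation, and three quoted theorems}

We write $B_r$ for the open ball of radius $r$ about $0\in\R^d$. If a compact set $K$ in the fiber of a submersion over $u$ lies in a product chart, and $u_k\to u$, we write $K_k$ for the corresponding set in the fiber over $u_k$. The frontier of $K$ in its fiber is $\partial K$.

We use three substantial results. The first is a form of the solution of Hilbert's fifth problem. For actions on manifolds it is due to Montgomery and Zippin \cite{MZ}.

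\begin{theorem}[Hofmann--Kramer {\cite[Theorem B]{HK}}]\label{T:HK}
Let $H$ be a closed subgroup of a locally compact group $A$. If $A/H$ is connected and locally contractible, and $A$ acts faithfully on it, then $A$ is a Lie group.
\end{theorem}

\begin{theorem}[Lazard \cite{Lazard}]\label{T:Laz}
Identify a simply connected nilpotent Lie group of dimension $d$ with its Lie algebra by the exponential map. Then the sum and the bracket of two elements are given by group words with rational exponents, and these words depend only on $d$.
\end{theorem}

\begin{theorem}[Edwards--Kirby \cite{EK}]\label{T:EK}
Given $d$ and $\eta,\ep>0$ there is $\delta>0$ with the following property. Let $K\subseteq\oB_3$ be compact, and let $g$ be an embedding of the $\eta$-neighborhood of $K$ in $\R^d$ which moves points less than $\delta$. Then $g$ agrees on $K$ with a homeomorphism of $\R^d$ which is supported in $B_4$ and moves points less than $\ep$. Moreover, the homeomorphism group of a closed manifold is locally contractible.
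\end{theorem}

In \cite[Theorem 5.1]{EK} the set $K$ is fixed. To obtain uniformity, replace $K$ by the union of the cubes which meet it in a fixed fine grid. There are only finitely many such unions.

\section{A groupoid of screens}

Two colliding points determine a scale, and a third point can be observed at that scale. In this section we assemble the possible positions of the third point into a space, the screen, and use (F4) to compare screens. We begin with examples.

\subsection{Examples}\label{S:examples}

Let $N$ be a simply connected nilpotent Lie group. Let $\delta_r$, for $r>0$, be a one-parameter group of automorphisms, with $\delta_r\delta_s=\delta_{rs}$, which contracts $N$ to the identity as $r\to0$. Choose an ellipsoid $Z$ in exponential coordinates which meets each nontrivial orbit once. A point of $C_n(N)$ can be written uniquely as
$$(x,\ x\,\delta_r(y_2),\ \ldots,\ x\,\delta_r(y_n)),\qquad y_2\in Z,\quad (1,y_2,\ldots,y_n)\in C_n(N).$$
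Define $C_n\{N\}$ by allowing $r=0$. Projections extend to $r=0$, since in these coordinates they are computed by translating and dilating the $y_i$. Axioms (F3) and (F4) are immediate, and $r$ is a collar coordinate.

Call a homeomorphism $f$ between open subsets of $N$ \emph{uniformly differentiable} if
$$(x,r,y)\longmapsto\delta_r^{-1}\big(f(x)^{-1}f(x\,\delta_r y)\big)$$
extends continuously to $r=0$ and is there an automorphism of $N$ as a function of $y$. The powers of such a map extend to $r=0$. So if a closed connected manifold $X$ has an atlas of charts in $N$ with uniformly differentiable transition maps, the local models glue to spaces $C_n\{X\}$. These form a Fulton--MacPherson structure. For the local triviality in (F2), use a continuous family of homeomorphisms of $X$ which near $x_0$ are the left translations taking $x_0$ to nearby points. Such a family is obtained by cutting off right-invariant vector fields.

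\begin{example}
For $N=\R^d$ and $\delta_r(y)=ry$, every diffeomorphism is uniformly differentiable, and we obtain the spaces $C_n\{M\}$ of \cite{Sinha}. If $\Gamma$ is a lattice in any $N$ as above, then $\Gamma\backslash N$ has an atlas whose transition maps are left translations. So nonabelian groups do occur.
\end{example}

\subsection{More than four points}

From now on we fix a Fulton--MacPherson structure on $X$.

\begin{notation}
Set $P=C_2\{X\}$ and $E=C_3\{X\}$. The map $P\to X\times X$ is the identity on the dense subspace $C_2(X)$, so it sends $\partial P$ to the diagonal. Let $S_x$ be the fiber of $\partial P$ over $x$. For $n\ge2$, let $E_n$ be the space of tuples $(u;v_3,\ldots,v_n)$ in which $u\in P$ and the $v_i$ are distinct points of $E_u$.
\end{notation}

By (F4), $E_n=C_n\{X\}$ for $n\le4$. The part of $E_n$ over $C_2(X)$ is $C_n(X)$, and it is dense by (F3). We repeatedly use the fact that an identity between continuous maps holds once it holds on this dense part. Axiom (F3) also shows that each $E_u$ is nonempty and locally homeomorphic to $X$, and hence infinite.

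\begin{lemma}\label{L:more}
For $2\le m\le n$, each map $C_n(X)\to C_m(X)$ which forgets and permutes points extends continuously to $E_n\to E_m$.
\end{lemma}

\begin{proof}
This is clear for forgetting the last point and for permuting the points $3,\ldots,n$. To exchange the points $1$ and $2$, apply the corresponding involution of $E$ to each $v_i$. To exchange $2$ and $3$ when $n\ge4$, apply the corresponding involution of $E_4$ to each $(u;v_3,v_j)$. The result is $(u';v_3',v_j')$, where $(u';v_3')$ depends only on $(u;v_3)$. The $v'_j$ differ from $v'_3$, and they differ from each other because the involution is injective. These operations generate all the maps in question.
\end{proof}

\subsection{Screens and similarities}

\begin{definition}
The \emph{screen} at $u\in P$ is the set $V_u=E_u\sqcup\{o,e\}$. If $u=(x_1,x_2)\in C_2(X)$, we identify $V_u$ with $X$ by $o=x_1$ and $e=x_2$. Let $V$ be the disjoint union of all screens.
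\end{definition}

\begin{proposition}\label{P:screens}
The topology of $E$ extends uniquely to a locally compact separable metrizable topology on $V$ with the following properties.
\begin{enumerate}
\item The map $V\to P$ is a submersion with continuous sections $o$ and $e$, and over $C_2(X)$ it is the product $C_2(X)\times X$.
\item For $u\in C_2(X)$ and $a,b,y\in V_u$ with $a\ne b$, set $[a,b]=(a,b)\in P$ and $\theta_{ab}(y)=y\in V_{[a,b]}$. These extend continuously to all $u\in P$ and all $a,b,y\in V_u$ with $a\neq b$.
\end{enumerate}
The projection $C_2(X)\times X\to X$ extends continuously to a map $q\colon V\to X$, which sends $V_u$ to $x$ when $u\in S_x$.
\end{proposition}

\begin{proof}
For $g=(u;a,b)\in E_4$ and $y\in E_u-\{a,b\}$, let the permutation $(13)(24)$ act on $E_4$ and $E_5$ by
$$g\mapsto g^*=([a,b];\kappa_g o,\kappa_g e),\qquad (u;a,b,y)\mapsto([a,b];\kappa_g o,\kappa_g e,\kappa_g y).$$
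These formulas define $[a,b]$ and a bijection $\kappa_g\colon V_u-\{a,b\}\to E_{[a,b]}$. If $g'=(u;a',b')$ and the points $a,b,a',b'\in E_u$ and $y\in V_u$ are distinct, then
$$\kappa_{g'}(y)=\kappa_{g''}(\kappa_g y),\qquad\text{where } g''=([a,b];\kappa_g a',\kappa_g b').$$
Indeed, this is an identity between projections from $E_7$, or from $E_6$ if $y$ is $o$ or $e$. Its right side is a projection $E_5\to E$. So $\kappa_{g'}\kappa_g^{-1}(z)$ is jointly continuous in $(g,g',z)$ wherever it is defined. The same holds if $g$ and $g'$ share points, as we see by passing through a third pair.

Each local section $g$ of $E_4\to P$ therefore gives a chart $\kappa_g$ on $V$, with values in a pullback of $E$. These charts are compatible with each other and with the topology of $E$, and we use them to topologize $V$. Countably many of them cover $V$, and any finite subset of a screen lies in a single one. So $V$ is locally compact, Hausdorff and second countable, and (1) holds. In a chart, $q$ is the third projection $E\to X$, and its stated property follows from (F1).

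It suffices to prove (2) locally. Applying a chart which contains $a$, $b$ and $y$, we may assume that they lie in $E_u$. Then $[a,b]$ was defined above, and $\theta_{ab}(y)=\kappa_{g^*}^{-1}(y)$ with $g=(u;a,b)$ is the required extension, even if $y$ is $a$ or $b$. Uniqueness holds because (2) makes each $\kappa_g$ and its inverse continuous.
\end{proof}

By density we have $\theta_{ab}(a)=o$, $\theta_{ab}(b)=e$ and $\theta_{oe}=\id$. Writing $\theta=\theta_{ab}$, we also see that $\theta_{\theta o,\theta e}$ is inverse to $\theta$ and that
$$[\theta a',\theta b']=[a',b'],\qquad \theta_{\theta a',\theta b'}\circ\theta=\theta_{a'b'}.$$
These expressions make sense because $\theta$ is injective, by the formula for it in the proof. So the $\theta_{ab}$ form a groupoid of homeomorphisms between screens, which we call \emph{similarities}. A similarity takes $(a,b)$ to $(a',b')$ exactly when $[a,b]=[a',b']$, and it is then unique, equal to $\theta_{a'b'}^{-1}\theta_{ab}$. It depends continuously on these four points.

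\begin{definition}
Let $A_u$ be the group of similarities from $V_u$ to itself. We topologize it by identifying $\gamma$ with $(\gamma o,\gamma e)$ in the closed subspace $\{(a,b):[a,b]=u\}$ of $C_2(V_u)$. Let $H_u$ be the stabilizer of $o$.
\end{definition}

The remarks above give the following.

\begin{corollary}\label{C:proper}
$A_u$ is a second countable locally compact group which acts continuously on $V_u$. It acts freely and properly on $C_2(V_u)$, and the orbits are the fibers of $(a,b)\mapsto[a,b]$.
\end{corollary}

\section{The boundary strata}

At this point $A_u$ could be trivial. We now show that over the boundary it is as large as in the classical case, where it consists of the translations and positive scalings of a tangent space.

\subsection{Statement of the theorem}

\begin{theorem}\label{T:strata}
The space $X$ is a closed manifold, say of dimension $d$, and $S$ is a $(d-1)$-sphere. For $u\in S_x$ we have $A_u=N_u\rtimes H_u$. Here $N_u$ is a simply connected nilpotent Lie group which acts simply transitively on $V_u$, and $H_u\cong\R$ is a one-parameter group of contracting automorphisms of $N_u$. The fiber of $\partial C_n\{X\}$ over $x$ is homeomorphic to $C_n(N_u)/(N_u\rtimes H_u)$.
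\end{theorem}

We call $N_u$ the \emph{tangent group} at $x$.

\subsection{Every direction appears on every screen}

The key step is the following consequence of the collar in (F2).

\begin{lemma}\label{L:directions}
Let $u\in S_x$, and let $D$ be a compact neighborhood of $o$ in $V_u$ which lies in a product chart. Then the map
$$\sigma\colon\partial D\to S_x,\qquad b\mapsto[o,b],$$
is onto. If $X$ is a $d$-manifold, $S$ is a manifold and $D$ is a closed $d$-ball, then $\sigma$ induces an isomorphism on reduced integral homology in degree $d-1$.
\end{lemma}

\begin{proof}
Choose $u_k\in C_2(X)$ converging to $u$. The product chart gives open embeddings $j_k$ of a neighborhood of $D$ in $X$. By continuity of $q$, the sets $D_k=j_k(D)$ converge to the point $x$. Put $x_k=j_k(o)$. Trivialize $(P,\partial P)$ over a neighborhood of $x$, and write $(x';w,t)$ for the point over $x'$ with collar coordinates $(w,t)\in S\times[0,1)$.

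Fix $w\in S$. For $0\le t\le\frac12$, the second point of $(x_k;w,t)$ traces a path in $X$ starting at $x_k$. Its other end converges to a point different from $x$. So for large $k$ the path leaves $D_k$, and there are $b_k\in\partial D$ and $t_k\in(0,\frac12]$ with
$$(x_k,j_k(b_k))=(x_k;w,t_k).$$
Pass to a subsequence on which $b_k\to b$ and $t_k\to t$. The left side converges to $[o,b]\in S_x$, and the right side to $(x;w,t)$. Hence $t=0$ and $\sigma(b)=w$.

For the second statement, let $O_k\subset X$ be the image of the collar over $x_k$ under the second projection. It is an open neighborhood of $x_k$, homeomorphic to the open cone on $S$, and it contains $D_k$ for large $k$. The composite $\partial D\to O_k-x_k\to S$ is an isomorphism on $\widetilde H_{d-1}$, since both groups are identified with $H_d(X,X-x_k)$. These composites converge uniformly to $\sigma$, so they are eventually homotopic to it.
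\end{proof}

\subsection{Proof of Theorem~\ref{T:strata}}

We omit the subscript $u$ on the groups.

For every $x$, the second projection identifies $(X,x)$ with $F/S$, based at the image of $S$. So $X$ is homogeneous, and each point has a cone neighborhood. Hence $X$ is locally contractible, and so is $V_u$, which is locally homeomorphic to it.

Apply Lemma~\ref{L:directions} with $D$ inside a connected neighborhood of $o$. For any distinct $a,b\in V_u$ we get $b'\in\partial D$ with $[a,b]=[o,b']$, so an element of $A$ takes $(a,b)$ to $(o,b')$. Therefore $A$ is transitive and $V_u$ is connected. By the open mapping theorem $V_u=A/H$, and by Theorem~\ref{T:HK} the group $A$ is a Lie group. Thus $V_u$ is a manifold, of some dimension $d\ge1$, and so is the homogeneous space $X$.

By Corollary~\ref{C:proper}, $H$ acts freely and properly on $V_u-o$. The quotient is a manifold of dimension $d-\dim H$, and $b\mapsto[o,b]$ maps it injectively to $S_x$. By Lemma~\ref{L:directions} this map is onto and the quotient is compact, so the map is a homeomorphism. Since $S\times(0,1)$ is open in $X$, we have $\dim S=d-1$, and hence $\dim H=1$.

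Let $\xi$ span the Lie algebra $\fh\subset\fa$ of $H$, and let $H^\circ$ be the identity component. We claim that $\ad\xi$ is invertible on $\fa/\fh$. Otherwise some $\eta\notin\fh$ normalizes $\fh$. Then $H^\circ$ fixes the points $\exp(s\eta)o$, which differ from $o$ for small $s\ne0$, and this contradicts freeness. So $\fa=\fh\oplus\fn$, where $\fn$ is the image of $\ad\xi$. The map
$$\Exp\colon\fn\to V_u,\qquad\eta\mapsto\exp(\eta)o,$$
is $H^\circ$-equivariant, and is a diffeomorphism near $0$.

Suppose that $H^\circ$ is a circle, and let $D$ be the image under $\Exp$ of a small invariant ball. Then $\sigma$ factors through the $(d-2)$-manifold $\partial D/H^\circ$, which contradicts the second statement of Lemma~\ref{L:directions}. So $H^\circ\cong\R$.

Next we locate the eigenvalues of $\ad\xi$ on $\fn$. None is purely imaginary, since that would give a periodic orbit in $V_u-o$. Suppose that real parts of both signs occur, and choose small nonzero vectors $\eta_+$ and $\eta_-$ in the expanding and contracting subspaces. As $t\to\infty$, the points $\Exp(\eta_-+e^{-t\ad\xi}\eta_+)$ converge to $\Exp(\eta_-)$, while their images under $\exp(t\xi)$ converge to $\Exp(\eta_+)$. This contradicts properness. So, changing the sign of $\xi$ if necessary, all real parts are negative.

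Eigenvalues add under the bracket, so $\fn$ is a nilpotent ideal. Let $N$ be the corresponding connected subgroup. It is normal in the identity component of $A$, which is transitive, and its orbit through $o$ is open. So all of its orbits are open and it is transitive. As $N=\exp\fn$, the map $\Exp$ is onto. It is also injective, being injective near $0$ and equivariant for a contraction. Hence $N$ is simply connected and acts simply transitively.

Now let $D$ be the image of a small solid ellipsoid whose boundary meets each nontrivial $H^\circ$-orbit once. Then $\sigma$ is the quotient map $(V_u-o)/H^\circ\to(V_u-o)/H$, a covering with group $H/H^\circ$. It is an isomorphism on $\widetilde H_{d-1}$, so it has one sheet. Thus $H=H^\circ$, $A=N\rtimes H$, and $S$ is a sphere.

Finally, $(v_1,\ldots,v_n)\mapsto([v_1,v_2];\theta_{v_1v_2}v_3,\ldots,\theta_{v_1v_2}v_n)$ induces a continuous bijection from $C_n(V_u)/A$ to the fiber of $\partial C_n\{X\}$ over $x$. Its inverse is continuous, since it is obtained by taking $v_1=o$ and $v_2=\sigma^{-1}(w)$ over $w\in S_x$. \qed

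\subsection{The tangent groups vary continuously}

For $u\in\partial P$ we identify $V_u$ with $N_u$ by $n\mapsto no$, and so with the Lie algebra of $N_u$. The isomorphism type of this algebra may depend on $u$. Let $V_\partial$ be the part of $V$ over $\partial P$. It is a manifold, since $\partial P$ is a sphere bundle over $X$.

\begin{lemma}\label{L:big}
For $u\in\partial P$, every compact subset of $V_u$ lies in a product chart.
\end{lemma}

\begin{proof}
Some contraction $\theta_{ab}\in H_u$ carries the set into a product chart about $o$. Extend $a$ and $b$ to local sections. Then $\theta_{ab}$ identifies $V$ near $u$ with its pullback along $u'\mapsto[a(u'),b(u')]$, a map which fixes $u$. Pull back the chart.
\end{proof}

\begin{proposition}\label{P:bundle}
With these linear structures, $V_\partial\to\partial P$ is a vector bundle, and the Lie bracket is continuous. Every similarity between its fibers is a polynomial map of degree at most $d$.
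\end{proposition}

\begin{proof}
A similarity $V_u\to V_{u'}$ conjugates $A_u$ to $A_{u'}$, and so conjugates the commutator subgroup $N_u$ to $N_{u'}$. It is therefore an isomorphism of Lie groups followed by a left translation. The former is linear, and the latter is polynomial of degree at most $d$ by the Baker--Campbell--Hausdorff formula. For the rest of the proof, let $u_k\to u$ in $\partial P$.

We first show that if $n_k\in N_{u_k}$ and $(n_ko,n_ke)$ converges to a pair of distinct points, then the limiting similarity $\gamma\in A_u$ lies in $N_u$. If it does not, then $\gamma$ or $\gamma^{-1}$ strictly contracts a left-invariant Riemannian metric on $V_u$, and so maps a large compact ball $K$ into its interior. For large $k$, either $n_k$ or $n_k^{-1}$ then maps $K_k$ into its interior. This is impossible, because left translations preserve Haar measure.

Let $n_a$ denote left translation by $a$. We claim that $a\mapsto n_ae$ is continuous on $V_\partial$. Suppose $a_k\to a$. Let $K\subset V_u$ be a closed ball with $o$ and $a$ in its interior, and let $G$ be a compact neighborhood of $\{(y,n_ye):y\in K\}$ in $C_2(V_u)$. By the previous paragraph, for large $k$ the connected set $\{(y,n_ye):y\in K_k\}$ misses the frontier of $G_k$. It contains $(o,e)\in G_k$, so it lies in $G_k$. The sequence $(a_k,n_{a_k}e)$ is thus relatively compact, and its only possible limit point is $(a,n_ae)$. This proves the claim.

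Since $n_a^{-1}=\theta_{a,n_ae}$, multiplication and inversion are continuous on $V_\partial$. For $m\ge1$, the $m$th power map is a continuous bijection of the manifold $V_\partial$, so it is a homeomorphism by invariance of domain. Hence rational powers are continuous. By Theorem~\ref{T:Laz}, so are addition and the bracket.

We turn to real scalars. Choose a norm on $V_u$, suppose $a_k\to a$ with $|a|<r$, and let $K'$ and $K$ be the closed balls of radii $r$ and $2r$. For large $k$ we have $0,a_k\in K'_k$ and $\frac12(K_k+K'_k)\subset K_k$. Induction on the number of binary digits gives $ta_k\in K_k$ for dyadic $t\in[0,1)$, and hence for all $t\in[0,1]$. Now suppose $t_k\to t$. Given $m$, choose a rational number $s$ with $0<t-s<1/m$ and write
$$t_ka_k=sa_k+m(t_k-s)\cdot(a_k/m).$$
By the bound just proved, applied to $a_k/m$, this sequence is relatively compact and its limit points lie within $O(1/m)$ of $ta$. As $m$ is arbitrary, $t_ka_k\to ta$.

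Finally, extend a basis of $V_u$ to local sections. By compactness of the unit sphere of coefficients, they are linearly independent over a neighborhood $U$ of $u$ in $\partial P$. They define a continuous bijection $U\times\R^d\to V_\partial|_U$, which is a homeomorphism by invariance of domain.
\end{proof}

\section{The canonical smooth structure}\label{S:smooth}

Near $\partial P$, the screens $V_u=X$ approximate nilpotent groups. This gives small charts on $X$. We show that charts of the same size have transition maps which are uniformly close to polynomials, and then correct the charts so that their transition maps are smooth.

\subsection{Charts and their sizes}

Fix a metric on $V$. A \emph{frame} at $u\in\partial P$ is a linear isomorphism $\lambda\colon\R^d\to V_u$. Fix a compact set $\Lambda$ of frames which contains one at each $u\in\partial P$.

\begin{definition}
An \emph{$\ep$-chart} at $u\in C_2(X)$ is an open embedding $\ph\colon\R^d\to X$, together with $\lambda_\ph\in\Lambda$, such that the points $(u,\ph(y))$ and $\lambda_\ph(y)$ of $V$ are at distance less than $\ep$ whenever $|y|\le1/\ep$.
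\end{definition}

Suppose that $\ph_k$ is an $\ep_k$-chart at $u_k$ and that $\ep_k\to0$. On a subsequence, $(u_k,\ph_k)$ converges locally uniformly to some $\lambda\in\Lambda$. We then have
\begin{equation}\label{E:inverse}
(u_k,z_k)\to\lambda(y)\quad\Longrightarrow\quad\ph_k^{-1}(z_k)\text{ is eventually defined and converges to }y.
\end{equation}
Indeed, in a product chart $\ph_k$ converges to $\lambda$ on any small ball about $y$. By a degree argument, the image of that ball eventually contains a fixed neighborhood of $\lambda(y)$. Also, by continuity of $q$, the diameter of $\ph_k(B_r)$ in $X$ tends to zero for each $r$.

\begin{lemma}\label{L:centered}
Given $\ep$, each $u=(x,x')\in C_2(X)$ close enough to $\partial P$ carries an $\ep$-chart with $\ph(0)=x$.
\end{lemma}

\begin{proof}
By compactness it suffices to treat $u$ near a given $u_0\in\partial P$. Choose $\lambda\in\Lambda$ at $u_0$. Lemma~\ref{L:big} gives embeddings $B_{1/\ep+2}\to V_u=X$ which converge uniformly to $\lambda$ as $u\to u_0$. The preimage of $x=o(u)$ tends to $0$. Precompose with the translation by this preimage, and then with a homeomorphism $\R^d\to B_{1/\ep+1}$ which is the identity on $\oB_{1/\ep}$.
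\end{proof}

A metric on $X$ need have no relation to the screens, so we compare charts by volume, using only its monotonicity under inclusion. By a \emph{measure} we mean a Borel probability measure on $X$ with full support and no atoms. Fix a number $L>11$.

\begin{definition}
A chart $\ph$ has \emph{size} $t$ with respect to a measure $\mu$ if
$$\mu(\ph(\oB_{10}))<t<\mu(\ph(B_L)).$$
Two charts $\ph$ and $\psi$ of size $t$, for the same $\mu$, are \emph{neighbors} if $\ph(\oB_9)$ meets $\psi(\oB_9)$.
\end{definition}

\begin{lemma}\label{L:transition}
Let $\ph_k$ and $\psi_k$ be neighboring $\ep_k$-charts, where $\ep_k\to0$ and the measure and size may depend on $k$. Then a subsequence of $\psi_k^{-1}\ph_k$ converges locally uniformly on $\R^d$ to a map $\lambda'^{-1}\theta\lambda$. Here $\lambda$ and $\lambda'$ are the limits of the frames of the charts, and $\theta$ is a similarity.
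\end{lemma}

\begin{proof}
Let the charts be at $u_k$ and $u'_k$, and assume that they converge to frames $\lambda$ at $u$ and $\lambda'$ at $u'$. Choose $a_k\in\ph_k(\oB_9)\cap\psi_k(\oB_9)$. The connected set $\psi_k(B_L)$ contains $a_k$ and has larger measure than $\ph_k(\oB_{10})$, so it contains a point $b_k\in\ph_k(\partial B_{10})$. Likewise $\ph_k(B_L)$ contains a point $c_k\in\psi_k(\partial B_{10})$.

These three points have bounded coordinates in both charts. We may assume that they converge to $a,b,c\in V_u$ and to $a',b',c'\in V_{u'}$. Then $a\ne b$ and $a'\ne c'$. One of the three pairs has distinct limits on both screens, for if $a'=b'$ and $a=c$, then $b\ne c$ and $b'\ne c'$. Renaming, let it be $(a_k,b_k)$.

This sequence converges in $P$ both to $[a,b]$ and to $[a',b']$. So $\theta=\theta_{a'b'}^{-1}\theta_{ab}$ is defined. Over $C_2(X)$ every similarity is the identity of $X$. By Proposition~\ref{P:screens}, it follows that $(u_k,z_k)\to z$ implies $(u'_k,z_k)\to\theta z$. Apply this to $z_k=\ph_k(y_k)$, for any convergent sequence $y_k$, and use \eqref{E:inverse}.
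\end{proof}

Let $\cT$ be the set of all limits which arise in this lemma. By Proposition~\ref{P:bundle} it consists of polynomial maps of degree at most $d$. It is closed under inversion, and it is compact by the lemma and a diagonal argument. So on each ball the elements of $\cT$ and their inverses have uniformly bounded derivatives of each order.

\begin{convention}
We write $o(1)$ for a quantity which tends to zero with $\ep$, uniformly in the charts, the measure and the size. An $\ep$-chart is an $\ep'$-chart for $\ep'>\ep$, so in the course of a proof we may replace $\ep$ by a larger $o(1)$ a bounded number of times.
\end{convention}

For neighbors $\ph$ and $\psi$, let $T_{\psi\ph}\in\cT$ be nearest to $\psi^{-1}\ph$ on $\oB_9$. By Lemma~\ref{L:transition}, on each fixed ball we have
\begin{equation}\label{E:T}
\psi^{-1}\ph=T_{\psi\ph}+o(1),\qquad T_{\chi\psi}T_{\psi\ph}=T_{\chi\ph}+o(1),
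\end{equation}
the latter for three mutual neighbors. The first estimate holds only in $C^0$. The second holds with derivatives, since it compares polynomials of bounded degree.

\begin{lemma}\label{L:cover}
There are $L$ and $Q$, depending only on $\Lambda$, with the following property. Given $\ep$ and measures $\mu_0$ and $\mu_1$, let $\mu=(1-s)\mu_0+s\mu_1$ with $s\in[0,1]$. For all small $t$, uniformly in $s$, there is a finite family of $\ep$-charts of size $t$ in which the sets $\ph(B_{1/2})$ cover $X$ and each chart has at most $Q$ neighbors, itself included.
\end{lemma}

\begin{proof}
Choose a continuous compactly supported function $\beta\colon V\to[0,1]$ which is positive on $o(P)$ and equal to one near $\bigcup_{\lambda\in\Lambda}\lambda(\oB_{11})$. Choose $L$ so that $\lambda^{-1}(\operatorname{supp}\beta)\subset B_{L-1}$ for all $\lambda\in\Lambda$. For $u\in C_2(X)$ set
$$m(u)=\int_X\beta(u,z)\,d\mu(z).$$
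We may assume that $\ep$ is small. If $\ph$ is an $\ep$-chart at $u$, then $\beta(u,\cdot)$ equals one on $\ph(\oB_{11})$, and by \eqref{E:inverse} it vanishes outside $\ph(B_{L-1})$. So $\ph$ has size $m(u)$.

The function $m$ is positive and continuous. It tends to zero at $\partial P$, because there the support of $\beta(u,\cdot)$ shrinks to a point. The fibers of $P\to X$ are connected, since a punctured closed connected manifold is. By compactness the maximum of $m$ on a fiber has a positive lower bound. So for small $t$ each fiber contains a point $u$ with $m(u)=t$, and all such points are close to $\partial P$. This is uniform in $s$. Lemma~\ref{L:centered} now gives, for every $x$, an $\ep$-chart $\ph_x$ of size $t$ with $\ph_x(0)=x$.

Choose points $x_1,x_2,\ldots$ for as long as possible, each outside the sets $\ph_{x_i}(B_{1/2})$ chosen before it. Let $\chi$ be any of the $\ph_x$. If $\ph_{x_i}$ is a neighbor of $\chi$, then by \eqref{E:T} the point $\chi^{-1}(x_i)$ lies in a ball depending only on $\cT$. If $\ph_{x_j}$ is another neighbor and $j>i$, then
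$$\tfrac12\le|\ph_{x_i}^{-1}(x_j)-\ph_{x_i}^{-1}(x_i)|\le C\,|\chi^{-1}(x_j)-\chi^{-1}(x_i)|+o(1),$$
where $C$ depends only on $\cT$. So the number of chosen neighbors of $\chi$ is bounded by a constant $Q$. As finitely many sets $\chi(B_1)$ cover $X$, the process stops.
\end{proof}

\subsection{Existence of adapted smooth structures}

We take $L$ and $Q$ at least as large as in Lemma~\ref{L:cover}. In this subsection and the next, a \emph{family} is a finite family of $\ep$-charts of size $t$ in which each chart has at most $Q$ neighbors. Its charts can be given colors $1,\ldots,Q$ so that distinct neighbors have distinct colors.

\begin{definition}\label{D:adapted}
A family is \emph{smooth to radius $r$} if for any two neighbors $\ph,\psi$ in it the following hold.
\begin{enumerate}
\item The map $\psi^{-1}\ph$ is smooth on $B_r\cap\ph^{-1}\psi(B_r)$.
\item Some polynomial map of degree at most $d$ is within $\ep$ of $\psi^{-1}\ph$, both in $C^2$ on that set and in $C^0$ on $\oB_9$.
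\end{enumerate}
A smooth structure on $X$ is \emph{$(\ep,\mu,t)$-adapted} if it is defined by the charts $\ph|_{B_2}$ of a family which is smooth to radius $2$ and for which the sets $\ph(B_1)$ cover $X$.
\end{definition}

The polynomial in (2) is necessarily $T_{\psi\ph}+o(1)$.

\begin{lemma}\label{L:average}
Fix $1\le r'<r\le3$. Let $\cA$ be a family which is smooth to radius $r$, and let $\chi$ be any $\ep$-chart of size $t$. On $O=\chi(B_4)\cap\bigcup_{\ph\in\cA}\ph(B_{r'})$ there is a map $g\colon O\to\R^d$ with the following property. For each $\ph\in\cA$, the map $g\ph$ is smooth on $B_r\cap\ph^{-1}(O)$ and equals $T_{\chi\ph}+o(1)$ there in $C^2$. In particular $g\chi=\id+o(1)$ in $C^0$.
\end{lemma}

\begin{proof}
Choose a smooth function $\rho\ge0$ which is supported in $B_r$ and equal to one on $B_{r'}$. Set
$$g=\sum_{\psi\in\cA}w_\psi\cdot(T_{\chi\psi}\circ\psi^{-1}),\qquad w_\psi=\frac{\rho\circ\psi^{-1}}{\sum_{\psi'}\rho\circ\psi'^{-1}}.$$
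Only neighbors of $\chi$ contribute, at most $Q$ of them at any point, and the denominator is at least one. So the functions $w_\psi\ph$ are bounded in $C^2$. Now
$$g\ph-T_{\chi\ph}=\sum_\psi(w_\psi\ph)\cdot(T_{\chi\psi}\circ\psi^{-1}\ph-T_{\chi\ph}),$$
and each term is $o(1)$ in $C^2$ by Definition~\ref{D:adapted} and \eqref{E:T}.
\end{proof}

\begin{proposition}\label{P:exist}
Given $\ep$ and a segment of measures, for all small $t$ and every $\mu$ in the segment there is an $(\ep,\mu,t)$-adapted smooth structure on $X$.
\end{proposition}

\begin{proof}
It suffices to turn the family of Lemma~\ref{L:cover} into one which defines an $(o(1),\mu,t)$-adapted structure. We replace each chart $\chi$ by $\chi h^{-1}$, where $h$ is a homeomorphism supported in $B_4$ with $h=\id+o(1)$. This changes neither sizes nor neighbors. It produces $o(1)$-charts whose unit balls cover $X$.

Set $r_c=3-(c-1)/Q$. We arrange by induction that the charts of colors at most $c$ are smooth to radius $r_c$. This holds for $c=1$, and the case $c=Q$ proves the proposition. Assume it for $c$, let $\ph$ range over the charts of colors at most $c$, and let $\chi$ have color $c+1$. Let $g$ be given by Lemma~\ref{L:average}, with $r=r_c$ and $r'=\frac12(r_c+r_{c+1})$. Set
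$$K=\oB_3\cap\chi^{-1}\Big(\bigcup_\ph\ph(\oB_{r_{c+1}})\Big).$$

By \eqref{E:T} and compactness of $\cT$, there is $\eta>0$, independent of small $\ep$, with the following property. For each $y\in K$, some $\ph^{-1}\chi$ carries the $2\eta$-ball about $y$ into a round ball contained in $B_{r'}\cap\ph^{-1}\chi(B_4)$. On this round ball $g\ph$ is $C^1$-close to $T_{\chi\ph}$, whose inverse is uniformly Lipschitz, so $g\ph$ is injective there. Thus $g\chi$ is injective on each of these $2\eta$-balls. Since it moves points by $o(1)$, it embeds the $\eta$-neighborhood of $K$.

Theorem~\ref{T:EK} gives a homeomorphism $h=\id+o(1)$, supported in $B_4$, which equals $g\chi$ on $K$. Put $\tilde\chi=\chi h^{-1}$. The set $\tilde\chi(B_{r_{c+1}})\cap\ph(B_{r_{c+1}})$ lies in $\chi(K)$, where $\tilde\chi^{-1}=g$. So on the overlap $\tilde\chi^{-1}\ph=g\ph$ is smooth and equals $T_{\chi\ph}+o(1)$ in $C^2$. Its inverse is then smooth and equals $T_{\ph\chi}+o(1)$ in $C^2$. Distinct charts of color $c+1$ are not neighbors, so we may treat them all at once. This completes the induction.
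\end{proof}

\subsection{Uniqueness of adapted smooth structures}

\begin{proposition}\label{P:unique}
There is $\ep_0>0$, independent of $\mu$ and $t$, such that for $\ep\le\ep_0$ any two $(\ep,\mu,t)$-adapted smooth structures are isotopic.
\end{proposition}

\begin{proof}
Let the structures be $\Sigma$ and $\Sigma'$, defined by families $\cA$ and $\cA'$. For $\chi\in\cA'$, apply Lemma~\ref{L:average} to $\cA$ with $r'=1$ and $r=2$. This gives a $\Sigma$-smooth map $g_\chi\colon\chi(B_4)\to\R^d$. Let $w_\chi=\rho\circ g_\chi$, where $\rho\colon\R^d\to[0,1]$ is smooth, supported in $B_{3/2}$ and equal to one on $B_{5/4}$. Then $w_\chi$ is supported in $\chi(B_{7/4})$ and equals one on $\chi(B_1)$.

Color $\cA'$, and define continuous maps $f_c\colon X\to X$, starting with $f_0=\id$. On $\chi(B_2)$, for $\chi$ of color $c$, set
$$f_c=\chi\circ\big((1-w_\chi)\cdot\chi^{-1}f_{c-1}+w_\chi\cdot g_\chi\big),$$
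and set $f_c=f_{c-1}$ elsewhere. We claim the following.
\begin{enumerate}
\item For all $\chi\in\cA'$ we have $\chi^{-1}f_c\chi=\id+o(1)$ on $B_4$.
\item On the union of the sets $\chi(B_1)$ of colors at most $c$, the map $f_c$ is smooth from $\Sigma$ to $\Sigma'$. There its expression in any charts $\ph|_{B_2}$ of $\cA$ and $\chi|_{B_2}$ of $\cA'$ is $T_{\chi\ph}+o(1)$ in $C^1$.
\end{enumerate}
In a target chart $\chi$ of color $c$, these follow by induction from Lemma~\ref{L:average} and the identity
$$\chi^{-1}f_c\ph-T_{\chi\ph}=(1-w_\chi\ph)(\chi^{-1}f_{c-1}\ph-T_{\chi\ph})+(w_\chi\ph)(g_\chi\ph-T_{\chi\ph}).$$
Here $w_\chi\ph$ is bounded in $C^1$, and the first term vanishes over $\chi(B_1)$. The estimates pass to the other target charts by \eqref{E:T} and the smoothness of $\cA'$ to radius $2$.

For small $\ep$, the map $f_Q$ is therefore a local diffeomorphism, and so a covering map. It is uniformly close to the identity, since the sets $\chi(B_9)$ have diameter $o(1)$. Hence it is homotopic to the identity and has one sheet. It is thus a diffeomorphism from $\Sigma$ to $\Sigma'$, and it is isotopic to the identity by the last part of Theorem~\ref{T:EK}.
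\end{proof}

\subsection{Proof of Theorem~\ref{T:main}}

By Theorem~\ref{T:strata}, $X$ is a closed manifold. Fix $\ep\le\ep_0$ and a segment of measures $\mu_s$. By Propositions~\ref{P:exist} and~\ref{P:unique}, there is $\tau>0$ such that each $(s,t)\in[0,1]\times(0,\tau)$ determines one isotopy class of adapted smooth structures. The pair $(\mu_s,t)$ enters Definition~\ref{D:adapted} only through finitely many strict inequalities. So a structure adapted to $(s,t)$ is adapted to all nearby pairs. The class is thus locally constant, and hence independent of $t$ and of the measure.

It is also independent of the remaining choices. An adapted structure stays adapted when $\ep$, $\Lambda$, $L$ or $Q$ is enlarged, and any two choices of $(\Lambda,L,Q)$ have a common enlargement. Given two metrics on $V$ and $\ep>0$, compactness of $\Lambda$ gives $\ep'$ such that every $\ep'$-chart for the first is an $\ep$-chart for the second. An isomorphism of Fulton--MacPherson structures preserves screens and similarities, so it carries one system of choices to another. This proves (1).

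For (2), we saw in Section~\ref{S:examples} that the $C_n\{M\}$ form a Fulton--MacPherson structure. Choose a Riemannian metric on $M$. Using the coordinates there and the uniqueness in Proposition~\ref{P:screens}, we identify the screen at $u\in S_x$ with $T_xM$, on which $N_u$ acts by translations. If $u_k=(x_k,x'_k)\to u$ and $r_k$ is the distance from $x_k$ to $x_k'$, then $(u_k,z_k)$ converges to $v\in T_xM$ exactly when $\exp_{x_k}^{-1}(z_k)/r_k$ does.

Let $\Lambda$ consist of the orthonormal frames. In Lemma~\ref{L:centered}, and hence in Lemma~\ref{L:cover}, we may use charts given on $\oB_{1/\ep}$ by $y\mapsto\exp_x(r\lambda y)$, where $r$ is the distance from $x$ to $x'$. By Lemma~\ref{L:transition}, neighboring charts have comparable values of $r$, and their centers are at distance $O(r)$. So their transition maps are smooth and are affine up to $O(r)$ in $C^2$ on $\oB_9$. Without any correction, this family shows that the given smooth structure is $(o(1),\mu,t)$-adapted for small $t$. \qed

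\section{Heisenberg tangent groups and contact structures}

When the tangent groups are not abelian, the smooth manifold of Theorem~\ref{T:main} can inherit further structure. We treat the simplest case. The Heisenberg group is $\R^{2n}\times\R$, for $n\ge1$, with the product
$$(z,s)(z',s')=(z+z',\ s+s'+\tfrac12\omega(z,z')),$$
where $\omega$ is the standard symplectic form. We do not require contact structures to be coorientable.

\begin{theorem}\label{T:contact}
The space $X$ has a Fulton--MacPherson structure whose tangent groups are all Heisenberg groups if and only if it is homeomorphic to a closed contact manifold.
\end{theorem}

\begin{proof}
Suppose that $X$ is a contact manifold. Darboux's theorem gives charts in the Heisenberg group whose transition maps $f$ preserve the kernel of the left-invariant form $\alpha=ds-\frac12\omega(z,dz)$. Such maps are uniformly differentiable for $\delta_r(z,s)=(rz,r^2s)$, as in \cite{Ponge}. To see this, give $z$ and $s$ weights one and two. The contact map $y\mapsto f(x)^{-1}f(xy)$ fixes the origin, so up to terms of higher weight it is $(Jz,\ cs+p(z))$, with $J$ linear and $p$ quadratic. In weight two, the contact condition reads
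$$dp=\tfrac12\omega(Jz,J\,dz)-\tfrac c2\,\omega(z,dz).$$
The left side is symmetric in $(z,dz)$ and the right side is skew. So $p=0$ and $(Jz,cs)$ is an automorphism, and Taylor's theorem gives uniform differentiability. Section~\ref{S:examples} now provides a Fulton--MacPherson structure. Its boundary screens are copies of the Heisenberg group, with left translations and the $\delta_r$ as similarities.

Conversely, suppose that all tangent groups are Heisenberg groups. A nontrivial $\gamma\in H_u$ acts on the center of the Lie algebra $V_u$ by a scalar $c$. Its eigenvalues on the quotient come in pairs $a$ and $c/a$. None of them is $c$, because $1$ is not an eigenvalue. So $\zeta_u=\operatorname{im}(\gamma-c)$ is the unique $\gamma$-invariant complement to the center. It is independent of $\gamma$, since $H_u$ is abelian. Its left translates form a contact structure on $V_u$, and these contact structures are preserved by all similarities.

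The hyperplane $\zeta_u$ depends continuously on $u$. Indeed, let $u_k\to u$, and let $D$ be a compact neighborhood of $e$ in $V_u-o$. The orbit $H_{u_k}e$ is connected and leaves $D_k$, so there is $\gamma_k\in H_{u_k}$ with $\gamma_ke\in\partial D_k$. A subsequence converges to a nontrivial $\gamma\in H_u$. By Proposition~\ref{P:bundle}, the linear maps $\gamma_k-c_k$ converge to $\gamma-c$. They all have rank $d-1$, so their images converge.

For a frame $\lambda$ at $u$, let $\alpha_\lambda$ be the pullback to $\R^d$ of a left-invariant form with kernel $\zeta_u$, normalized to have norm one at the origin. It is defined up to sign, and it depends continuously on $\lambda$ in the $C^\infty$ topology. Take a family which defines an adapted smooth structure, and write $\alpha_\ph$ for $\alpha_{\lambda_\ph}$. By Lemma~\ref{L:transition} and the $C^2$ estimate in Definition~\ref{D:adapted}, on overlaps we have
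$$(\psi^{-1}\ph)^*\alpha_\psi=c_{\psi\ph}\,\alpha_\ph+o(1)\quad\text{in }C^1,$$
where the constants $|c_{\psi\ph}|$ are bounded above and away from zero.

Let $\rho\ge0$ be smooth, supported in $B_2$ and equal to one on $B_1$. Near a point of $\ph(B_1)$ set
$$\alpha=\sum_\psi\operatorname{sign}(c_{\psi\ph})\,(\psi^{-1})^*(\rho\,\alpha_\psi).$$
For small $\ep$, changing $\ph$ changes at most the sign of $\alpha$. In the chart $\ph$ we have $\alpha=w\alpha_\ph+o(1)$ in $C^1$, where $w\ge1$ is bounded in $C^1$. Hence
$$\alpha\wedge(d\alpha)^n=w^{n+1}\,\alpha_\ph\wedge(d\alpha_\ph)^n+o(1),$$
which is nowhere zero for small $\ep$. The kernels of these forms define a contact structure on $X$.
\end{proof}

Tangent groups are invariant under isomorphism. So every closed contact manifold of dimension at least three has a Fulton--MacPherson structure which is not isomorphic to the classical structure of any smooth manifold.

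\end{document}
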